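\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Mod}{\operatorname{Mod}}

\title{Random Cusped 3-Manifolds are Persistently Foliar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By shearing taut foliations of sutured handlebodies, we show that random link exteriors and random punctured surface bundles are persistently foliar, as are all of their finite covers. In particular, every non-trivial surgery on a random knot carries a coorientable taut foliation, and the foliation obstruction to Anosov flows on cusped 3-manifolds vanishes generically.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact orientable 3-manifold bounded by tori. Following \cite{Sch}, we call $X$ {\it persistently foliar} if one can single out a slope on each boundary torus so that every Dehn filling avoiding all of these slopes carries a coorientable taut foliation. Two lines of work lead to this property. First, if $X$ is the non-singular part of a pseudo-Anosov flow, then a double cover of $X$ is persistently foliar. Schmalian used this to find the first cusped hyperbolic manifolds without veering triangulations \cite{Sch}; other obstructions have since appeared in \cite{Hall, SS}. Second, the L-space conjecture led Delman and Roberts to conjecture that every knot in $S^3$ without non-trivial L-space or reducible surgeries is persistently foliar \cite{DR21}. In this article we show that a random cusped 3-manifold has this property.

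The available data point in both directions. More than 50000 small once-cusped census manifolds have several L-space fillings, so are not persistently foliar \cite{Dun, Sch}. Yet all but 12 of the non-alternating prime knots with at most 16 crossings are persistently foliar \cite{Dun}. General constructions for fibred manifolds and knot exteriors give only a range of slopes around the longitude \cite{Rob, KaR, LR}. The constructions which reach all slopes start from a special Seifert surface or diagram. They cover, for instance, many composite and arborescent knots, two-bridge links and $(1,1)$-knots \cite{DR20, DR21, San, SZ, LN}.

We use two standard random models. Let $S$ be a compact orientable surface of genus $g$ with $p\geq 1$ boundary circles. Let $\Mod(S)$ be its mapping class group, in which boundary circles may be rotated and permuted. An element $w\in\Mod(S)$ determines a manifold $X(w)$ as follows.
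\begin{itemize}
\item[-] {\it Link model} ($p=2b$ and $2g+p\geq 4$): glue two genus $g$ handlebodies, each containing $b$ trivial arcs, by $w$. Then $X(w)$ is the exterior of the resulting link. For $g=0$ this is a link in $b$-bridge position in $S^3$.
\item[-] {\it Bundle model} ($2g+p\geq 5$): $X(w)$ is the mapping torus of $w$.
\end{itemize}
Call $w$ {\it good} if $X(w)$ and all its finite covers are persistently foliar, the excluded slopes being those of $\partial S$ and its preimages. Fix a finite index subgroup $G\leq\Mod(S)$ and any probability measure $\mu$ whose support generates $G$ as a semigroup. Let $w_n$ be the product of $n$ independent samples of $\mu$.

Our foliations come from a deterministic result, whose terms are defined in Section \ref{defs}. It concerns manifolds $X(m_1,\dots,m_\ell)$ obtained by inserting powers of Dehn twists along a chain of curves. The rest of the manifold, called the frame, may be arbitrarily complicated. It enters only through one number and two signs.

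\begin{proposition}\label{twisting}
Every $N$-tame frame $H(c,c')$ has signs $\epsilon,\epsilon'\in\{\pm1\}$ with the following property. Let $c=c_1,\dots,c_\ell=c'$ be a full chain. There is a constant $C$, depending only on the chain, such that if
$$|m_j|>C \text{ for all } j,\qquad \epsilon m_1>C+2N,\qquad \epsilon' m_\ell>C+2N,$$
then $X(m_1,\dots,m_\ell)$ and all its finite covers are persistently foliar. The excluded slopes are those of the holes.
\end{proposition}

We have no control over the two signs. However, a long chain with random signs has many chances to match them. Call a mapping class {\it pure} if it preserves each boundary circle. The {\it type} of $(u,v)\in G\times G$ is the pair of permutations that $u$ and $v$ induce on the boundary circles.

\begin{proposition}\label{blocks}
Let $\eta>0$ and $d\geq1$. For each type there is a finite list of pure elements, all products of $d$-th powers of elements of $G$, with the following property. Let $u,v$ be independent, with laws $\mu^{*s},\mu^{*t}$, and choose $\phi$ uniformly from the list for the type of $(u,v)$. If $s$ and $t$ are large enough, then $u\phi v$ is good with probability at least $1-\eta$.
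\end{proposition}

A counting argument then gives the main result:

\begin{theorem}\label{main}
In both models, the probability that $X(w_n)$ and all of its finite covers are persistently foliar tends to $1$ as $n\to\infty$. The excluded slopes are the meridians in the link model and the boundary slopes of the fibre in the bundle model.
\end{theorem}

So with probability tending to $1$, all surgeries on a random link with no meridional coefficient simultaneously carry coorientable taut foliations. The same holds for closures of random braids, see Section \ref{examples}. Random bundles, and random links in $S^3$ with $b\geq3$, are hyperbolic \cite{Mah, IM}. Theorem \ref{main} therefore shows that the obstruction of \cite{Sch}, although effective in the census, says nothing about a typical cusped hyperbolic manifold in these models. We do not decide whether such a manifold has a veering triangulation, and we obtain no rate of convergence.

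\section{Acknowledgements}

Several ideas below are borrowed. Changing holonomy along a rectangle and filling solid tori with monkey saddles are operations of Gabai \cite{Gab92}, and Theorem \ref{filling} is a variant of \cite[Theorem 4]{Sch} and \cite[Example 4.22]{Cal07}. Moving boundary slopes with a sequence of arcs is due to Roberts \cite{Rob}, and was carried to non-product sutured manifolds by Li and Roberts \cite{LR}. Meridional cusps are the basis of \cite{DR20}. Santoro \cite{San} combines them with drilling out twisting circles, and his is the closest earlier construction to ours. The arc surgery in Lemma \ref{tethers} is in the style of Hatcher \cite{Hat}, and the reduction modulo primes follows Dunfield and Thurston \cite{DT}.

\section{Definitions}\label{defs}

All foliations are cooriented and of class $C^0$. Their leaves can be smoothed \cite{Cal01}, and a closed manifold with a taut foliation is not an L-space \cite{OS, Bow, KR}.

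A {\it sutured manifold} $(H,\gamma)$ has its boundary divided by annuli $\gamma$, the {\it sutures}, into surfaces $R_+$ and $R_-$, cooriented outwards and inwards respectively. It is {\it taut} if $H$ is irreducible and $R_\pm$ are incompressible and Thurston norm minimising in $H_2(H,\gamma)$. We use two classical results.
\begin{itemize}
\item[-] A taut sutured manifold with $H_2(H,\gamma)\neq0$ has a taut foliation which is tangent to $R_\pm$, is transverse to $\gamma$, and has no Reeb annuli in $\gamma$ \cite[Theorem 4.2]{Gab83}. After an isotopy it is transverse to any chosen fibration of $\gamma$ by arcs, which we call {\it vertical}.
\item[-] The leaves of a taut foliation are $\pi_1$-injective \cite{Nov}. For this, and for general position of discs, in class $C^0$ see \cite{Sol}.
\end{itemize}

A {\it fence} is an embedded rectangle $[0,1]\times J$ transverse to a foliation, such that each horizontal arc $[0,1]\times\{t\}$ is properly embedded in a leaf. Its {\it feet} are $\{0\}\times J$ and $\{1\}\times J$. To {\it shear} along the fence is to cut along it and reglue by $\mathrm{id}\times f$, where $f$ is an increasing homeomorphism of $J$. We regard this as changing the foliation in a thin box around the fence, leaving the manifold unchanged.

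Let $F$ be a compact planar surface with $h\geq4$ boundary circles, called {\it holes}. A {\it dividing curve} is a simple closed curve $c\subset F$ with at least two holes on each side, the sides being labelled {\it up} and {\it down}. We thicken $c$ to an annulus $c\times[-1,1]$ and call the two complementary surfaces the {\it pages} of $c$. A {\it tether} is an arc in a page running from $c$ to a hole. In each page we fix disjoint {\it standard} tethers, one for each hole. The {\it complexity} of an arc in a page is its least number of intersections with the standard tethers, up to isotopies which fix $c$ pointwise but may rotate the holes.

A {\it chain} is a sequence of dividing curves $c_1,\dots,c_\ell$ such that $c_j$ and $c_{j+1}$ cross twice and exactly two holes change label between them, one in each direction. We say these two holes are {\it swapped}. Any up hole and any down hole of $c_j$ can be swapped by a suitable $c_{j+1}$. The chain is {\it full} if every hole is swapped at least once.

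A {\it frame} is a disjoint union of handlebodies $H$ whose boundary consists of two disjoint copies $F_0,F_1$ of $F$ together with annuli. We glue the bottom of $F\times I$ to $F_0$ and the top to $F_1$, and require the result to be connected and orientable. Let $T_j$ be the Dehn twist about $c_j$. Cutting $F\times I$ along $\ell$ successive levels and regluing by $T_1^{m_1},\dots,T_\ell^{m_\ell}$ gives a manifold $X(m_1,\dots,m_\ell)$ bounded by tori.

Dividing curves $c\subset F_0$ and $c'\subset F_1$ make the frame into a sutured manifold $H(c,c')$, in which $c$ and $c'$ are sutures. The up page of $c$ and the down page of $c'$ lie in $R_+$, and the other two pages lie in $R_-$. An annulus of $\partial H-(F_0\cup F_1)$ is a suture if it joins $R_+$ to $R_-$. Otherwise it belongs to $R_+$ or $R_-$ and is called a {\it fold}.

An {\it $N$-disc for $c$} is a properly embedded disc $D\subset H$ whose boundary crosses the sutures in spanning arcs, called {\it rungs}, such that:
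\begin{itemize}
\item[(D1)] there are no rungs on $c'$, and at least three on $c$, each of the form $\{\text{point}\}\times[-1,1]$;
\item[(D2)] at most one arc of $\partial D\cap (R_+\cup R_-)$ has no end on $c$;
\item[(D3)] every other such arc lies in a page of $c$, is essential there, and has complexity at most $N$.
\end{itemize}
We define $N$-discs for $c'$ symmetrically. The frame $H(c,c')$ is {\it $N$-tame} if:
\begin{itemize}
\item[-] it is taut and has an $N$-disc for $c$;
\item[-] for each tether of complexity at most $N+h$ in the up page of $c$, it has an $N$-disc for $c'$ which misses both this tether and the down page of $c$.
\end{itemize}

\section{Proof of Theorem}

\subsection{Filling the cusps}

Call a foliation of $X$ {\it folded} if each boundary torus is a union of essential annuli of two alternating kinds, both of which occur. The {\it walls} are transverse to the foliation and foliated as suspensions. The {\it folds} lie in leaves, and these leaves continue into the interior of $X$ across both boundary circles of the fold. A {\it cut leaf} is a component of what remains of a leaf when the interiors of the folds are deleted.

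\begin{theorem}\label{filling}
Suppose $X$ has a folded foliation in which no cut leaf is a closed surface and every cut leaf adjacent to a fold is non-compact. Then $X$ and its finite covers are persistently foliar, the excluded slopes being those of the folds. The foliations of the fillings are transverse to the cores of the filling tori.
\end{theorem}

\begin{proof}
The hypotheses pass to finite covers, so we only consider $X$. Blow up each leaf containing a fold to a product region, and delete the parts of these regions lying over the interiors of the folds. Every wall now has at each end a collar $\sigma\times[0,1]$. Here $\sigma$ is a boundary circle of a non-compact cut leaf $L$, and $L\times[0,1]$ is foliated as a product. Choose disjoint properly embedded rays in these leaves, one starting from each $\sigma$. By shearing along $\text{ray}\times[0,1]$ we can prescribe the holonomy of any collar without altering the rest of the boundary foliation.

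On one boundary torus, list the walls and folds cyclically as $C_1,\Phi_1,C_2,\Phi_2,\dots$. The coorientation points alternately into and out of $X$ along the folds. Write $C_i=U_i\cup V_i\cup W_i$ in this order, where $U_i\cup V_i$ is the collar next to $\Phi_{i-1}$. Prescribe the holonomy of $U_{i+1}$ to be the mirror image, across $\Phi_i$, of that of $W_i$. Inside the filling torus we may then lay a foliated copy of $W_i\times[0,1]$ along $\Phi_i$, joining $W_i$ to $U_{i+1}$.

What is left is a solid torus with sutures $V_i$. These are not meridians, because the filling slope differs from that of the folds. Foliate this solid torus by a stack of monkey saddles transverse to its core \cite[Example 4.22]{Cal07}, and prescribe the holonomy of each $V_i$ to match.

Do this at every boundary torus. A leaf which meets a filling torus also meets a collar. It therefore contains, as a closed subset, a covering space of a non-compact cut leaf. The remaining leaves are non-compact by hypothesis. A foliation without compact leaves is taut.
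\end{proof}

\subsection{Three lemmas on fences}

The first lemma says which slopes we can produce by shearing along fences with feet on a given torus.

\begin{lemma}\label{torus}
Let $x,y$ be a homology basis of a torus, fibred by vertical circles of class $y$. Let $\mathcal G$ be a foliation transverse to these circles and oriented in the direction of $x$. Let $J_1,\dots,J_r$ be disjoint vertical arcs, and suppose that:
\begin{itemize}
\item[(a)] every half-leaf meets the interior of some $J_i$;
\item[(b)] there is an annulus of closed leaves of class $x$;
\item[(c)] some closed path of class $y+sx$ consists of forward leaf segments and subarcs of the interiors of the $J_i$.
\end{itemize}
Then for every integer $m>s$ we can cut and reglue along the $J_i$ to obtain a foliation by circles of class $y+mx$.
\end{lemma}

\begin{proof}
From each endpoint of each $J_i$, follow the leaf in both directions until it meets the interior of one of the arcs. By (a), these segments and the $J_i$ cut the torus into finitely many rectangles, each a band of leaves running from an arc to an arc. Form the directed graph whose vertices are the $J_i$ and whose edges are the rectangles. It embeds in the torus.

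Conditions (b) and (c) give directed cycles $z_0,z_1$ of classes $x$ and $y+sx$, which must share a vertex. Every directed cycle crosses the vertical circles positively. So it has non-zero intersection number, and hence a common vertex, with $z_0$ or $z_1$. Every vertex has incoming and outgoing edges, so every edge lies on a directed path from a cycle to a cycle. It follows that every edge lies on a directed cycle.

Let $z$ be a sum of directed cycles using all the edges. Since $y+mx=[z_1]+(m-s)[z_0]$, for small $\delta>0$ there are $t_0,t_1>0$ such that $\delta z+t_0z_0+t_1z_1$ has class $y+mx$. Give each rectangle a non-atomic transverse measure of full support whose mass is its weight in this cycle. The two sides of $J_i$ receive the same mass, and we reglue so as to match the measures. The new foliation has an invariant measure of full support and class $y+mx$, so it is conjugate to the linear foliation of that slope.
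\end{proof}

The second lemma supplies fences in product regions. Let $\Sigma$ be a compact surface in which some boundary circles are declared {\it active}. A {\it system} is a family of disjoint arcs, one starting on each active circle, which all end on inactive circles.

\begin{lemma}\label{tethers}
If systems $\mathbf a,\mathbf b$ cross $N$ times, there is a sequence of systems $\mathbf a=\mathbf a_0,\dots,\mathbf a_r=\mathbf b$, with $1\leq r\leq N+2$, in which consecutive members are disjoint.
\end{lemma}

\begin{proof}
First replace $\mathbf a$ by a parallel copy, so that all endpoints are distinct. If an arc $b$ of $\mathbf b$ meets $\mathbf a$, take the crossing nearest the inactive end of $b$, say with the arc $a$. Replace $a$ by the arc which runs beside $a$ from its active end to this crossing, and then beside $b$ to its inactive end. Replace the other arcs of $\mathbf a$ by parallel copies. The new system is disjoint from $\mathbf a$ and has fewer crossings with $\mathbf b$. Now repeat.
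\end{proof}

Cover $[0,1]$ by successive intervals $J_0,\dots,J_r$, where consecutive ones overlap and the others are disjoint. Then the sets $\mathbf a_i\times J_i$ are disjoint unions of fences in $\Sigma\times[0,1]$. On each active annulus their feet form a {\it staircase} from the bottom to the top.

The frame is not a product, and we know nothing about its foliation. The third lemma shows that a single disc nevertheless lets us climb a suture with only two fences.

\begin{lemma}\label{disc}
Let $\mathcal F$ be a taut foliation of $H(c,c')$ transverse to the vertical arcs of the sutures. Let $D$ be an $N$-disc for $c$ with vertical rungs, and let $Z$ be a finite union of fences missing $D$. Then there is a rung $r$ on $c$, with adjacent boundary arcs $\alpha_\pm\subset R_\pm$, and there are disjoint fences $B_\pm$ with vertical feet, such that:
\begin{itemize}
\item[-] $B_\pm$ misses $Z$ and the suture $c'$, and has a parallel copy of $\alpha_\pm$ as a horizontal side;
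\item[-] each $B_\pm$ has a foot close to $r$, and a short leaf segment in the suture joins interior points $p_\pm$ of these two feet.
\end{itemize}
\end{lemma}

\begin{proof}
Put $D$ in general position. Its tangencies with $\mathcal F$ are then finitely many interior centres and saddles, lying in distinct leaves. A loop in $D$ which lies in a leaf is null-homotopic in that leaf, so has trivial holonomy. By the Poincar\'e--Bendixson theorem, every regular leaf of the induced foliation of $D$ is thus a circle or an arc joining two rungs. The singular leaf through a saddle is a figure eight, or a loop with two tails, or has four tails. All tails end on rungs.

Number the rungs $r_1,\dots,r_s$ in order, so that the exceptional arc of (D2), if present, joins $r_s$ to $r_1$. The curve $\partial D$ runs through the rungs alternately with and against the coorientation. Hence a regular leaf joining $r_i$ to $r_j$ has $|i-j|$ odd. Call it {\it long} if $|i-j|>1$.

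We claim that some rung on $c$ meets no long leaf. Suppose not. Among long leaves with an end on $c$, choose one joining $r_i$ to $r_j$, where $i<j$, with $j-i$ minimal. Then $j-i\geq3$, and by (D2) one of $r_{i+1},r_{i+2}$ lies on $c$. A long leaf from that rung cannot cross the chosen leaf, so it ends on one of $r_i,\dots,r_j$. This contradicts minimality.

Let $r$ be a rung as in the claim, and let $r_\pm$ be the rung at the other end of $\alpha_\pm$. These are distinct by (D1). Every regular leaf from $r$ ends on $r_+$ or $r_-$. Since leaves do not cross, there is a point of $r$ above which they end on $r_+$ and below which they end on $r_-$. This point lies on a leaf with four tails.

The arcs from $r$ to $r_+$ vary continuously, except at finitely many leaves consisting of a loop with two tails. Such a loop bounds a disc $E$ in its leaf of $\mathcal F$, and the limiting arcs from the two sides differ by an isotopy across $E$. No other arc of either family meets $E$, since these arcs reach $\partial H$ and cannot cross $\partial E\subset D$. The same applies to the horizontal arcs of $Z$, and the two tails do not enter $E$ for the same reason. We may therefore interpolate by sweeping across $E$ inside a thin product neighbourhood of it. Treat the arcs from $r$ to $r_-$ in the same way.

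We now have two rectangles, which meet only along the tail from $r$ to the four-tailed saddle. At the saddle their sides turn in opposite directions. Push each rectangle slightly along the leaves, towards the side to which it turns, and round the corner. They become disjoint fences, and we may keep their feet vertical. Finally, prolong each a little beyond the leaf of the saddle. This leaf provides the points $p_\pm$.
\end{proof}

\subsection{Foliations from twisting}

\begin{proof}[Proof of Proposition \ref{twisting}]
{\it Step 1: a first foliation.} Write the product region as $F\times[\frac34,\ell+\frac14]$. For each $j$ remove the solid torus $c_j\times[-1,1]\times[j-\frac14,j+\frac14]$, and call its boundary $\mathbb T_j$ an {\it active torus}. The rest of the manifold splits into:
\begin{itemize}
\item[-] the frame $H$;
\item[-] the {\it stacks} $P\times[j-\frac14,j+\frac14]$, where $P$ is a page of $c_j$;
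\item[-] the regions $Q_j=F\times[j+\frac14,j+\frac34]$, for $1\leq j<\ell$.
\end{itemize}
Coorient up pages upwards and down pages downwards. Then $Q_j$ is a sutured manifold. Its sutures are $c_j$ at the bottom, $c_{j+1}$ at the top, and the annuli over the holes which are not swapped. The annuli over the two swapped holes are folds, one in $R_+$ and one in $R_-$.

Each $Q_j$ is a product sutured manifold. To see this, draw $F$ on a sphere with the holes along the equator and with $c_j,c_{j+1}$ great circles through the poles. The vertical disc over an equatorial arc between neighbouring holes crosses the sutures exactly twice, so is a product disc. These discs cut $Q_j$ into two balls, in each of which $R_+$ and $R_-$ are discs. Regluing products along product discs gives a product.

Foliate the stacks and the $Q_j$ as products, and foliate $H$ by Gabai's theorem. There are no closed leaves in $H$, since a handlebody contains no closed incompressible surface. The result is folded along the original boundary tori, each of which contains a fold because the chain is full.

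The torus $\mathbb T_j$ is fibred by the vertical circles bounding the rectangles $\{\text{point}\}\times[-1,1]\times[j-\frac14,j+\frac14]$. We choose the product structures and the foliation of $H$ to be compatible with this fibration, so that the foliation is transverse to these circles. Let $y$ be their class, oriented by the coorientation. Let $x$ be the class of $c_j$, oriented so that filling along $y+mx$ inserts $T_j^m$.

{\it Step 2: climbing through the frame.} Attach product collars $R_\pm\times[0,1]$ to $H$, and regard the four stacks next to $H$ as parts of these collars. Extend discs vertically through the collars. On $\mathbb T_1$ use a height coordinate in which the suture $c$ of $H$ is $[0,1]$ and the two neighbouring stacks are $[-1,0]$ and $[1,2]$.

Apply Lemma \ref{disc} to an $N$-disc for $c$, with $Z$ empty. Truncate $B_-$ at height $-\frac12$ and $B_+$ at height $\frac32$. Define $\epsilon$ so that the short segment from $p_-$ to $p_+$ runs in the direction $\epsilon x$. Shear along $B_\pm$ so that a leaf travelling in this direction is carried from height $-\frac14$ to $p_-$, and then from $p_+$ to height $\frac54$.

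In the page containing $\alpha_+$ there is a tether $\tau_+$ of complexity at most $N+h$ which misses $B_+$ and starts just after the foot of $B_+$. If $\alpha_+$ ends on a hole, take a parallel copy of it. Otherwise $\alpha_+$ cuts the page in two, and the relevant piece contains a hole because $\alpha_+$ is essential. Follow the standard tether from this hole until it first reaches $\alpha_+\cup c$, and then follow the boundary of the piece to the required starting point. In the same way choose $\tau_-$ starting just before the foot of $B_-$. Let $Z$ consist of the two fences
$$\tau_-\times[-\tfrac34,-\tfrac18]\qquad\text{and}\qquad\tau_+\times[\tfrac98,\tfrac74],$$
and let $J_-,J_+$ be their feet on $\mathbb T_1$. We have arranged that:
\begin{itemize}
\item[($*$)] the leaf leaving $J_-$ at height $-\frac14$ in the direction $\epsilon x$ reaches $J_+$ at height $\frac54$, in less than one turn.
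\end{itemize}

The sheared foliation of the collared frame is still taut. Indeed it has no closed leaves, and every leaf meeting a suture meets a vertical transversal from $R_-$ to $R_+$. By tameness there is an $N$-disc for $c'$ missing $Z$. We make its rungs vertical by rotating the holes of $F_1$. Apply Lemma \ref{disc} to this disc and $Z$, and repeat the construction at $\mathbb T_\ell$. This defines $\epsilon'$. The new shears affect neither $\mathbb T_1$, nor $Z$, nor the outer halves of the collars. Note that $\epsilon$ and $\epsilon'$ were chosen without reference to the rest of the chain or to the $m_j$.

{\it Step 3: climbing through the products.} On each page along which a stack meets a region $Q_j$, choose a standard tether ending at a hole which is not swapped in $Q_j$. This is possible since the page has at least two holes, only one of which is swapped. Every stack and every $Q_j$ now has a system at each end; next to $H$ we use the tethers from Step 2. Changing the product structures away from the active tori, we may assume the two systems are in minimal position.

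Join them by the staircases of Lemma \ref{tethers}, and merge the end fences of neighbouring pieces along their common tethers. In a stack next to $H$, the first fence of the staircase is the one from Step 2, and the others are placed in the outer half of the collar. Call all the staircase fences {\it free}. They are pairwise disjoint, and each has one foot on an active torus and one on a wall. There is a constant $C$, depending only on the chain, such that $\mathbb T_j$ carries at most $C$ free feet for $1<j<\ell$, and at most $C+2N$ for $j=1,\ell$.

{\it Step 4: filling the active tori.} We apply Lemma \ref{torus} to the free feet on $\mathbb T_j$, replacing $x$ by $-x$ if $m_j<0$. Condition (b) holds on the suture of a neighbouring region $Q_i$.

If $1<j<\ell$, all leaves on $\mathbb T_j$ are horizontal circles, and the interiors of the feet cover all heights. This gives (a). For (c), climb each foot and pass to the next along a leaf, which takes at most one turn per foot.

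On $\mathbb T_1$ the same reasoning applies outside the heights $(-\frac12,\frac32)$. Since $m_1$ has sign $\epsilon$, the segment in ($*$) completes the path required in (c). A leaf within the heights $(-\frac12,\frac32)$ crosses the vertical circle through $J_-$ on every turn. If it misses the interior of $J_-$, it passes above height $-\frac14$, and so by ($*$) it meets the interior of $J_+$. This gives (a). The torus $\mathbb T_\ell$ is treated in the same way.

In each case $|m_j|$ exceeds the number of free feet, and hence the number $s$ in (c). So we can shear along the free fences to foliate every $\mathbb T_j$ by circles of class $y+m_jx$. These shears do not interfere with one another, and their other effect is only to change the holonomy of the walls. Capping with meridian discs gives a folded foliation of $X=X(m_1,\dots,m_\ell)$.

{\it Step 5: non-compactness.} The core of the $j$-th filling torus is isotopic to $c_j$, so it is homologous in $X$ to a sum of holes. A compact cut leaf has boundary parallel to the holes, so its algebraic intersection number with this core is zero. But the core is positively transverse to the foliation. Therefore every cut leaf meeting an active torus is non-compact.

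Every fence along which we sheared has a foot on an active torus. Hence a cut leaf meeting a region where we sheared also meets an active torus. A cut leaf adjacent to a fold follows a page until it reaches such a region or an active torus, so it is non-compact. A closed cut leaf would miss all these regions and tori, so would be a closed leaf of the foliation of Step 1, and there are none. Theorem \ref{filling} now applies.
\end{proof}

\subsection{Random frames are tame}

Return to the surface $S$. Choose disjoint curves $e_1,\dots,e_g$ which cut $S$ into a planar surface $F$ with $h=2g+p$ holes. The manifold $X(uv)$ contains a copy of $S\times I$ such that regluing successive levels by $f_1,\dots,f_\ell$ gives $X(uf_1\cdots f_\ell v)$. Its complement $H_{u,v}$ is a frame. In the link model it consists of two trivial tangle exteriors, and in the bundle model it is another copy of $S\times I$.

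Passing from $S\times I$ to $F\times I$ drills out the curves $e_i$. They are filled back in along slopes different from those of the holes, and this remains true in finite covers. So whenever Proposition \ref{twisting} applies to $H_{u,v}$, the element $uT_1^{m_1}\cdots T_\ell^{m_\ell}v$ is good.

Call a pair of dividing curves $(c,c')$ {\it adapted} to $(u,v)$ if:
\begin{itemize}
\item[-] each curve separates the two holes of every $e_i$, and has $\lceil p/2\rceil$ circles of $\partial S$ on its up side;
\item[-] $H_{u,v}(c,c')$ has no folds, except in the bundle model with $g=0$, where it has exactly one fold in each of $R_+$ and $R_-$.
\end{itemize}
Adapted pairs exist, and the condition depends only on the labels of the holes and the type of $(u,v)$.

Let $\bar S$ be the capped-off surface, and let $E\subset H_1(\bar S;\mathbb Q)$ be the Lagrangian spanned by the $e_i$. In the link model, call $(u,v)$ {\it transverse} if $E$ injects into the homology of both genus $g$ handlebodies. In the bundle model, call it transverse if $E\cap vu(E)=0$. For $g=0$ this is no condition.

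\begin{lemma}\label{taut}
If $(u,v)$ is transverse and $(c,c')$ is adapted, then $H_{u,v}(c,c')$ is taut.
\end{lemma}

\begin{proof}
Write $H=H_{u,v}$ and orient the sutures as the boundary of $R_+$. The surfaces $R_+$ and $R_-$ are planar, with the same number $\kappa$ of components. Call a set of at least two sutures {\it null} if its sum is zero in $H_1(H;\mathbb Q)$. We claim that there are at most $\kappa$ disjoint null sets.
\begin{itemize}
\item[-] In the link model $\kappa=2$. By transversality, the $e_i$ and the meridians of the arcs form a basis for the homology of each component of $H$. So the sutures of each component satisfy only one relation.
\item[-] In the bundle model with $g=0$ we have $\kappa=1$. The sutures other than $c'$ form a basis of $H_1(H;\mathbb Q)$, so again there is only one relation.
\item[-] In the bundle model with $g\geq1$ we have $\kappa=2$. Projecting to $H_1(\bar S;\mathbb Q)$ shows that a null set containing one of the sutures $c,e_1,\dots,e_g$ at one end of $H$ contains all of them, and likewise at the other end. No null set consists of circles of $\partial S$ alone. Such a set would contain all of them, coherently oriented, whereas for $p\geq2$ both labels occur.
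\end{itemize}
This proves the claim. In all cases no suture bounds a disc in $H$.

Now let $\Sigma$ represent $[R_+]\in H_2(H,\gamma)$. Cap off trivial boundary circles, join oppositely oriented boundary circles by annuli, and discard closed components, which are null-homologous. This does not increase the norm, and leaves one boundary circle on each suture. The boundary of each planar component is a null set, so
$$-\chi(\Sigma)\geq|\pi_0(\gamma)|-2\kappa=-\chi(R_\pm).$$
A compression of $R_\pm$ would give $\kappa+1$ planar components, which is also impossible. Finally, handlebodies are irreducible.
\end{proof}

To find discs, view $S$ as a finite area hyperbolic surface with small cusp neighbourhoods removed, and represent curves and arcs by geodesics. Essential curves are taken to be non-peripheral.

\begin{lemma}\label{arcs}
Let $z_n$ be the random walk driven by $\mu$ or by its reflection. Let $f\in\Mod(S)$, let $e$ be an essential curve, and let $\eta>0$. There is a number $\Lambda$ with the following property. For every finite set $A$ of essential curves and arcs, and all large enough $n$, with probability at least $1-\eta$ each geodesic $fz_n(a)$, $a\in A$, crosses $e$ at least three times and is cut by $e$ into segments of length at most $\Lambda$.
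\end{lemma}

\begin{proof}
Almost every sample path converges to a point of the Gromov boundary of the curve graph \cite[Theorem 1.1]{MT}. This means that there is a minimal filling lamination $\lambda$ contained in every Hausdorff limit of the curves $fz_n(a)$, for every essential curve $a$ \cite{Kla, Ham}. An essential arc $a$ is disjoint from an essential curve, so the limits of $fz_n(a)$ do not cross $\lambda$.

The complementary regions of $\lambda$ are ideal polygons and once-punctured ideal polygons. Every limit therefore consists of leaves of $\lambda$ and some of the finitely many simple geodesics in these regions. Each half-leaf either goes straight out a cusp or accumulates on $\lambda$, and every leaf has a half of the second kind, which crosses $e$ infinitely often. By compactness, the segments of all these leaves in $S-e$ have length bounded in terms of $\lambda$ and $e$. So almost surely there is a finite bound, independent of $a$, for which the conclusion holds for each $a$ eventually. Choose $\Lambda$ to exceed this bound with probability greater than $1-\eta$.
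\end{proof}

\begin{proof}[Proof of Proposition \ref{blocks}]
There are finitely many types. Shrinking $\eta$, it is enough to treat one type and to bound by $4\eta$ the probability that $(u,v)$ has this type and $u\phi v$ is not good. Choose $k$ with $(3/4)^k<\eta$.

{\it The chain.} Choose a chain $c_1,\dots,c_\ell$ such that, writing $i'=\ell+1-i$, the pair $(c_i,c_{i'})$ is adapted for each $i\leq k$, and the subchain $c_k,\dots,c_{k'}$ is full. To do so, start with adapted labellings at the two ends and make $k-1$ swaps at each end. If $g\geq1$, swap the two holes of $e_1$. If $g=0$, swap the two ends of a bridge in the link model, and the two holes lying on folds in the bundle model. Then join the resulting labellings by a sequence of swaps involving every hole. Let $C$ be the largest constant of Proposition \ref{twisting} for the subchains $c_i,\dots,c_{i'}$.

{\it The list.} Let $\psi\in G$ be supported in $F$, preserve each hole, and be pseudo-Anosov on $F$. Our list consists of the elements
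$$\phi=\psi^q\,T_1^{m_1}\cdots T_\ell^{m_\ell}\,\psi^q.$$
The exponents $m_j$ with $k<j<k'$ are fixed and larger than $C$. For $i\leq k$ we take $m_i=\pm M_i$ and $m_{i'}=\pm M_i$, with all $4^k$ choices of sign. The numbers $q$ and $M_i$ are chosen below. We take all exponents divisible enough that each factor is the $d$-th power of an element of $G$. For $i\leq k$ put
$$\phi_i=T_1^{m_1}\cdots T_{i-1}^{m_{i-1}},\qquad \phi_i'=T_{i'+1}^{m_{i'+1}}\cdots T_\ell^{m_\ell},\qquad H_i=H_{u\psi^q\phi_i,\ \phi_i'\psi^qv}(c_i,c_{i'}).$$
We will arrange that, outside an event of probability $3\eta$, each $H_i$ is $N_i$-tame for every choice of signs, with $M_i>C+2N_i$.

{\it Tautness.} Suppose $g\geq1$. For a large prime $P$, the group $G$ surjects onto the perfect group $\mathrm{Sp}(2g,\mathbb F_P)$, so the walk equidistributes there. The proportion of Lagrangians over $\mathbb F_P$ not transverse to a given one is $O(1/P)$. Hence $(u,v)$ is transverse with probability at least $1-\eta$ once $s$ and $t$ are large. The maps $\psi$ and $T_j$ preserve $E$, so in that case all the $H_i$ are taut by Lemma \ref{taut}. For $g=0$ they are always taut.

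{\it The discs.} In the link model, fix a disc in the trivial tangle exterior bounded by an essential curve of $S$, and use its two copies.

In the bundle model we use vertical discs $a\times I$. The up page of $c_i$ has at least three holes, because $h\geq5$. One of them is a circle $\sigma\subset\partial S$ not lying on a fold. Given a tether in this page, there is an arc $a$ in the page which misses the tether, has both ends on $\sigma$, and encircles one other hole. This arc is essential in $S$, and $a\times I$ is our candidate disc for $c_{i'}$. Finitely many such arcs suffice for all tethers of bounded complexity. Any one such arc in the up page of $c_{i'}$ gives a candidate disc for $c_i$.

In both models the candidate disc for $c_i$ meets the copy of $S$ containing $c_i$ in a curve or arc of the form
$$\phi_i^{-1}\psi^{-q}z(a_0),$$
which we make geodesic. Here $z$ is $u^{-1}$ or $(vu)^{-1}$, and $a_0$ ranges over a finite set not depending on $u$ and $v$. The discs for $c_{i'}$ similarly give $\phi_i'\psi^qz(a_0)$, with $z=v$ or $vu$. Each $z$ is distributed as a long random walk. We discuss $c_i$, the other end being symmetric.

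{\it Choice of $q$.} If $g=0$, then (D2) follows from (D1) and we take $q=0$. If $g\geq1$, we need every arc in which the geodesic meets $F$ to cross $c_i$. Apply Lemma \ref{arcs} with $e=e_1$. It gives a finite set $\mathcal A$ of isotopy classes of essential arcs in $F$, independent of $a_0$, which contains all arcs of $z(a_0)\cap F$ at both ends outside an event of probability $\eta$.

Consider the arc and curve graph of $F$. Since $\phi_{i+1}(c_i)=\phi_i(c_i)$, the distance from $\phi_i(c_i)$ to $\phi_{i+1}(c_{i+1})$ equals that from $c_i$ to $c_{i+1}$. So all the curves $\phi_i(c_i)$ lie in a ball which does not depend on the exponents. Pseudo-Anosov maps act loxodromically on this graph \cite{MM}. Hence for large $q$ every arc of $\psi^{-q}(\mathcal A)$ has distance at least $2$ from this ball, and so crosses every $\phi_i(c_i)$. This gives (D2).

{\it Choice of $M_i$.} Suppose $M_1,\dots,M_{i-1}$ have been chosen. Then there are finitely many possibilities for $\phi_i$ and $\phi_i'$. Apply Lemma \ref{arcs} to each, with $f=\phi_i^{-1}\psi^{-q}$ and $e=c_i$, and likewise at the other end. Arcs of bounded length in a page have bounded complexity. So there is $N_i$ such that (D1) and (D3) hold with $N=N_i$ for all the candidate discs, outside an event of probability $\eta/k$. The set of candidates depends on $N_i$, but this is not circular because $\Lambda$ does not depend on $A$. Choose $M_i>C+2N_i$.

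{\it Matching the signs.} Fix $(u,v)$ of the given type outside the exceptional events, and reveal the signs of $(m_i,m_{i'})$ for $i=1,\dots,k$ in turn. The frame $H_i$ is determined before the $i$-th pair is revealed, and so are the signs $(\epsilon,\epsilon')$ that Proposition \ref{twisting} assigns to it. The $i$-th pair therefore agrees with them with conditional probability $\frac14$. If it does, Proposition \ref{twisting} applies to $H_i$ and $c_i,\dots,c_{i'}$, whatever the later signs are, and $u\phi v$ is good. The probability that this never happens is $(3/4)^k<\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $d$ so that the identity lies in the support of $\mu^{*d}$. Fix $\eta>0$, and let $\nu_\theta$ be the uniform measure on the list that Proposition \ref{blocks} gives for the type $\theta$. Each listed element is a word in the support of $\mu$ of length divisible by $d$. Padding with the identity, we may assume these words have a common length $K$. Hence for some $\rho>0$ we can write
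$$\mu^{*K}=\rho\sum_\theta\nu_\theta+\nu,$$
where $\nu$ is a non-negative measure.

Divide the first $WK$ steps of $w_n$ into $W=\lfloor n/K\rfloor$ windows of length $K$. We sample the product in each window independently, as follows. For each $\theta$, with probability $\rho$ we label the window $\theta$ and sample from $\nu_\theta$. Otherwise we leave it unlabelled and sample from the normalisation of $\nu$. Call a window {\it matched} if its label is the type of $(u,v)$, where $u$ and $v$ are the products of the steps before and after it. Let $Y$ be the number of matched windows.

A window is matched with probability $\rho$, independently of its $u$ and $v$. Proposition \ref{blocks} applies to all but a bounded number of windows, so
$$\mathbb E\big[\,Y\cdot\mathbf 1_{\{w_n\text{ is not good}\}}\big]\leq\rho\eta W+O(1).$$

For a permutation $\pi$ induced by an element of $G$, let $Y_\pi$ count the windows labelled $(\sigma,\sigma^{-1}\pi)$, where $\sigma$ is the permutation induced by the preceding steps. Given the earlier windows, this has probability $\rho$, so $Y_\pi$ is binomial with mean $\rho W$. Labelled windows are pure, so $Y=Y_\pi$ when $\pi$ is the permutation induced by $w_n$. As there are finitely many $\pi$, we have $Y\geq\rho W/2$ with probability tending to $1$.

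Together these estimates show that $w_n$ fails to be good with probability at most $2\eta+o(1)$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

\section{More Examples}\label{examples}

We spell out Theorem \ref{main} for three familiar families. Each conclusion holds with probability tending to $1$.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Random manifold & Fillings with a coorientable taut foliation\\
\hline\hline
Exterior of a plat closure on $2b\geq4$ strands & all with no meridional slope\\
\hline
Exterior of a closed braid on $s\geq4$ strands & all with no meridional slope\\
\hline
Once-punctured surface bundle of genus $g\geq2$ & all\\
\hline
\end{tabular}
\end{center}

The first row is the link model with $g=0$. For the second, the braid group on $s$ strands maps onto a finite index subgroup of $\Mod(S)$, where $g=0$ and $p=s+1$. The mapping torus is the exterior of the closed braid and its axis. The meridian of the axis is not the boundary slope of the fibre, so we may fill it. For the third row, the only slope excluded by Theorem \ref{main} gives a closed surface bundle, which is foliated by its fibres. In particular, a random such bundle has no L-space filling at all.

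If $\mu$ charges the identity and generates the whole braid group, the links in the first two rows are knots with probability bounded away from $0$ for large $n$. The conclusions therefore survive conditioning on being a knot. By Theorem \ref{filling} our foliations are transverse to the cores of the surgeries. So every non-meridional rational slope on a random knot is realised by a taut foliation of its exterior meeting the boundary in circles, which is the stronger form of the property considered by Delman and Roberts \cite{DR21}.

\end{document}
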